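\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\reg}{reg}
\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\e}{\mathbf{e}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Entropy rigidity for dissipative Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the smooth transitive Anosov flows on closed $3$-manifolds whose SRB measure has maximal entropy, without assuming that a volume is preserved. A flow has a smooth time change with this property exactly when one of its weak bundles is smooth. This settles a question of De Simoi, Leguil, Vinhage and Yang. More precisely, we show that the best regularity of such a time change is the sum of the regularities of the two weak bundles. The class $C^4$ turns out to be critical: rigidity holds for $C^4$ time changes, while every smooth volume preserving Anosov flow on a $3$-manifold has a $C^{4-\varepsilon}$ time change whose volume has maximal entropy. The construction of the time change is microlocal and works in any dimension. We also classify the dissipative flows on $3$-manifolds with a Lipschitz strong stable bundle.
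\end{abstract}

\tableofcontents

\section{Introduction}

A transitive Anosov flow comes with two distinguished invariant measures. The \emph{Sinai-Ruelle-Bowen (SRB) measure} governs the statistics of Lebesgue almost every orbit, and the \emph{measure of maximal entropy} governs those of the closed orbits. They agree for algebraic flows, and the \emph{entropy rigidity} problem asks for all the flows for which they agree.

On $3$-manifolds the answer is known when a volume is preserved. Here we solve the problem also for \emph{dissipative} flows, those with no absolutely continuous invariant measure, and we find the degree of smoothness at which rigidity begins.

\subsection{Entropy rigidity}

Let $X$ be a smooth ($C^\infty$) vector field on a closed connected manifold $\M$, generating a transitive Anosov flow $\varphi_t$ with splitting
\[T\M = \R X \oplus E_s \oplus E_u.\]
We call $\R X \oplus E_{s}$ and $\R X \oplus E_{u}$ the \emph{weak bundles}, and write $\mu^+$ for the SRB measure. If $f > 0$, the SRB measure of the time change $X/f$ is the normalisation of $f\mu^+$. Say that $X$ is \emph{$C^k$-synchronisable} if there is a positive $f \in C^k(\M)$ for which this is the measure of maximal entropy of $X/f$. Parry \cite{Par86} showed that every $X$ is $C^k$-synchronisable for some $k > 0$, and in dimension three his construction gives some $k > 1$. Entropy rigidity is thus a question about regularity.

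Katok \cite{Kat82} proved that the Liouville measure of a negatively curved surface has maximal entropy only in constant curvature. A proof of his conjecture for negatively curved metrics in higher dimensions has recently been announced \cite{OAI26}. Foulon \cite{Fou01} extended Katok's theorem to contact Anosov flows on $3$-manifolds, and conjectured that an invariant volume should suffice. This was proved by De Simoi-Leguil-Vinhage-Yang \cite{DLVY20} for flows of class $C^k$, $k \geq 5$, and again by Gogolev \cite{Gog26}. Both proofs rely on area preserving normal forms, and \cite[Question 2]{DLVY20} asks whether a flow whose SRB measure has maximal entropy is algebraic when no volume is given. Our main result gives the complete answer.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth transitive Anosov vector field on a closed $3$-manifold. The following are equivalent:
\begin{enumerate}
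\item[1.] $X$ is $C^4$-synchronisable;
\item[2.] $X$ is $C^\infty$-synchronisable;
\item[3.] at least one of the two weak bundles is smooth.
\end{enumerate}
\end{theorem}

The flows in Item 3 were studied by Ghys \cite{Ghy93}. They are also the flows for which Ceki\'c-Paternain \cite[Sections 4.3 and 6]{CP22} establish horocyclic invariance of an SRB measure and analyse resonant forms at zero. Ghys' results give:

\begin{corollary}\label{cor:class}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[1.] If $\mu^+$ has maximal entropy, then one weak bundle is smooth. Up to finite covers, the flow is then topologically orbit equivalent to the suspension of a toral automorphism or to the geodesic flow of a hyperbolic surface. In particular $\M$ is not hyperbolic.
\item[2.] Conversely, if one weak bundle is smooth, then $X$ has a smooth time change whose SRB measure has maximal entropy. It is unique up to smooth conjugacy and constant rescaling.
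\end{enumerate}
\end{corollary}

The flows in Item 2 need not be algebraic, see \S\ref{ssec:examples}. Our proof treats volume preserving and dissipative flows together, and does not use \cite{DLVY20}.

\subsection{The critical regularity}

For a closed orbit $\gamma$ in dimension three, let $e^{\lambda^u_\gamma}$ and $e^{-\lambda^s_\gamma}$ be the moduli of the eigenvalues of the linearised Poincar\'e map. Set
\begin{equation}\label{eq:theta}
\theta_u := 1 + \inf_\gamma \frac{\lambda^u_\gamma}{\lambda^s_\gamma}, \qquad \theta_s := 1 + \inf_\gamma \frac{\lambda^s_\gamma}{\lambda^u_\gamma}.
\end{equation}
Both numbers equal $2$ if a volume is preserved, and both lie in $(1, 2)$ otherwise (see \S\ref{ssec:srb}). Theorem \ref{thm:main} is part of the following sharp statement.

\begin{theorem}\label{thm:sharp}
For $X$ as in Theorem \ref{thm:main}, synchronisability is described by the table:
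\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
{\rm\textbf{Cases}} & \begin{tabular}{@{}c@{}}a weak bundle\\ is smooth\end{tabular} & \begin{tabular}{@{}c@{}}neither is smooth,\\ volume preserving\end{tabular} & \begin{tabular}{@{}c@{}}neither is smooth,\\ dissipative\end{tabular}\\
\hline\hline
$C^k$-synchronisable & all $k \leq \infty$ & $k < 4$ & $k < \theta_u + \theta_s$\\
\hline
not $C^k$-synchronisable & no $k$ & $k \geq 4$ & $k > \theta_u + \theta_s$\\
\hline
\end{tabular}
\end{center}
Moreover, if $\reg$ denotes the supremum of the $k$ for which a bundle is $C^k$, then
\begin{equation}\label{eq:sum}
\sup\{k \mid X \text{ is $C^k$-synchronisable}\} = \reg(\R X \oplus E_u) + \reg(\R X \oplus E_s).
\end{equation}
\end{theorem}

We do not decide the case $k = \theta_u + \theta_s$ in the last column. Parry's time change is only as regular as one weak bundle, so \eqref{eq:sum} contains a gain of derivatives as well as an obstruction. The obstruction is proved only in dimension three, but the gain is general. Write $C^k_*$ for the H\"older-Zygmund spaces.

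\begin{theorem}\label{thm:sync}
Let $X$ be a smooth transitive Anosov vector field on a closed manifold of any dimension. Assume the weak unstable and weak stable bundles are of class $C_*^{\beta_u}$ and $C_*^{\beta_s}$, where $\beta_u, \beta_s > 0$. Then there is a positive $f \in C_*^{\beta_u + \beta_s}(\M)$ such that the SRB measure of $X/f$ has maximal entropy.
\end{theorem}

\begin{corollary}\label{cor:counter}
Every smooth volume preserving Anosov flow on a closed $3$-manifold has a time change of class $C^4_*$, hence $C^k$ for all $k < 4$, whose invariant volume has maximal entropy.
\end{corollary}

Such flows exist on hyperbolic manifolds \cite{FoH13}, so Foulon's conjecture is false below the class $C^4$. In particular, the statement for $C^k$ flows with $k \geq 2$ announced in the preprint \cite{Yan18} cannot hold for $k < 4$.

\subsection{Strong bundles}

Foulon-Hasselblatt \cite{FoH03} showed that a volume preserving Anosov flow on a $3$-manifold with Lipschitz $E_s \oplus E_u$ is contact or a constant time suspension. Dissipative flows with one $C^1$ strong foliation form an exceptional case in the rigidity theorem of Gogolev-Leguil-Rodriguez Hertz \cite{GLRH25}, who ask for their classification. For flows of class $C^{1+}$ they are flexible, by Gu-Shi \cite{GS26}. For smooth flows our method gives:

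\begin{theorem}\label{thm:strong}
Let $X$ be a smooth transitive dissipative Anosov vector field on a closed $3$-manifold. If $E_s$ is Lipschitz, then either $E_s$ is smooth or the flow is a constant time suspension.
\end{theorem}

\subsection{Examples}\label{ssec:examples}

Let $X_0$ be the geodesic vector field of a closed oriented hyperbolic surface, let $U_s, U_u$ be the horocyclic vector fields, and let $b$ be a $C^1$-small smooth function. Consider
\[X_0 + bU_s, \qquad (1 + U_u b)^{-1}(X_0 + bU_u).\]
The first field preserves the weak stable foliation of $X_0$ and expands its normal bundle at unit rate. The field $X_0 + bU_u$ preserves the weak unstable foliation, contracts its normal bundle at unit rate, and has divergence $U_ub$. For both displayed fields $\lambda^u_\gamma$ is therefore the period of $\gamma$, so their SRB measures have maximal entropy by Lemma \ref{lemma:sync} below. They are dissipative if $b$ vanishes on a closed orbit along which $U_sb$, respectively $U_ub$, is positive. Thus the literal answer to \cite[Question 2]{DLVY20} is negative.

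The quasi-Fuchsian flows of \cite{Ghy92} and \cite[Section 8]{CP22} also belong to the first column of the table. The geodesic flow of a surface of variable negative curvature belongs to the second column, by \cite{Ghy87}.

\subsection{The method}

The expansion rate of the flow may be read on $E_u$, or on the quotient by the weak stable bundle. The first function is smooth along unstable leaves and the second along stable leaves. They differ by the flow derivative of a function $w$ which measures the angle between the weak bundles. To leading order $w$ is the \emph{product} of the slopes of the two bundles, and its regularity at frequencies conormal to neither foliation is the \emph{sum} of their regularities. We show that this quantity is exactly what limits synchronisation.

Several ingredients have precedents. The wavefront set of the weak bundles is studied in \cite{GGP22} and used in \cite{CP22}. The gain of regularity in a product is familiar from nonlinear wave equations \cite{Rau79}. The distributions of Section \ref{sec:rough} are a version of the templates of Tsujii-Zhang \cite{TZ23}, also used in \cite{GLRH25}, and our coordinates are modelled on those of Hurder-Katok \cite{HK90}.

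\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} recalls background and introduces the function $w$.
\item In Section \ref{sec:sync} we construct the time change, proving Theorem \ref{thm:sync} and Corollary \ref{cor:counter}.
\item Section \ref{sec:rough} shows that a weak bundle which is not smooth is rough at every scale.
\item In Section \ref{sec:rigid} we prove Theorems \ref{thm:main} and \ref{thm:sharp}, and Corollary \ref{cor:class}.
\item Section \ref{sec:strong} contains the proof of Theorem \ref{thm:strong}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Set $N := T\M/\R X$, and let $N_s, N_u \subset N$ be the images of $E_s, E_u$, of ranks $d_s, d_u$. They have the same regularity as the weak bundles. Write $E_{u/s}^*$ for the annihilator of $\R X \oplus E_{u/s}$. For background on Anosov flows see \cite{FH19}, and for pseudodifferential operators on the spaces $C^k_*$ see \cite[Chapter 13]{Tay96}.

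\subsection{Regularity along the leaves}

A continuous function is of class $C^k_u$ if it is $C^k$ on the plaques of the weak unstable foliation with locally uniform bounds, and its leafwise derivatives of order at most $k$ are continuous on $\M$. The class $C^k_s$ is defined likewise, and both notions extend to sections of bundles.

By a \emph{flow box} centred at $z$ we mean a small smooth chart $(t, \xi, \eta) \in \R \times \R^{d_s} \times \R^{d_u}$ in which $X = \partial_t$, $N_s(z) = \{d\eta = 0\}$ and $N_u(z) = \{d\xi = 0\}$. In a flow box
\[N_u = \{d\xi = \sigma^u d\eta\}, \qquad N_s = \{d\eta = \sigma^s d\xi\},\]
where the \emph{slopes} $\sigma^u, \sigma^s$ are small matrices independent of $t$. The weak unstable plaque through $(0, x, 0)$ is a graph $\{\xi = V(x, \eta)\}$. We use the following standard facts, together with their counterparts for $-X$.

\begin{enumerate}
\item[(P1)] The bundle $N_u$ is $C^\infty_u$. The holonomy $x \mapsto V(x, \eta)$ is absolutely continuous, and its Jacobian $J(x, \eta)$ is positive and $C^\infty_u$, see \cite{LMM86}.
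\item[(P2)] A continuous function which is uniformly smooth along weak unstable leaves and along strong stable leaves is smooth, see \cite{Jou88}.
\item[(P3)] If $\dim \M = 3$ and $1 < \theta < \theta_u$, then $N_u$ is $C^\theta$ and $E_u$ is $C^{\theta - 1}$. This is the bunching estimate of \cite{Has94}; the bunching condition follows from \eqref{eq:theta} since closed orbit measures are dense among invariant measures.
\end{enumerate}

\begin{lemma}\label{lemma:wf}
Let $F \in C^\infty_u$ be compactly supported in a flow box, and let $\Gamma$ be a closed cone whose interior contains $E_u^* \setminus 0$ over the closure of the box. Then for every $L$
\[|\widehat{F}(\zeta)| \leq C_L \|F\|_{C^L_u} (1 + |\zeta|)^{-L}, \qquad \zeta \notin \Gamma.\]
In particular, functions of class $C^\infty_u$ have wavefront set in $E_u^*$.
\end{lemma}

\begin{proof}
Substitute $\xi = V(x, \eta)$ in the Fourier integral. For fixed $x$ the gradient of the phase in $(t, \eta)$ has length at least $c|\zeta|$, and by (P1) the amplitude $FJ$ is smooth in $(t, \eta)$ with uniform bounds. Integrating by parts $L$ times gives the estimate.
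\end{proof}

\subsection{SRB measures and time changes}\label{ssec:srb}

Fix a smooth metric on $N$ and define $r^u$ and $\bar r^u$ by
\[|\det d\varphi_t|_{N_u}| = \exp \int_0^t r^u \circ \varphi_s\, ds, \qquad |\det d\varphi_t|_{N/N_s}| = \exp \int_0^t \bar r^u \circ \varphi_s\, ds.\]
Then $r^u$ depends smoothly on the point and on $N_u$, while $\bar r^u$ depends smoothly on the point and on $N_s$. In particular $r^u \in C^\infty_u$ and $\bar r^u \in C^\infty_s$. Two H\"older functions are \emph{cohomologous} if their difference is $Xv$ with $v$ H\"older.

\begin{lemma}\label{lemma:sync}
Let $f > 0$ be H\"older. The SRB measure of $X/f$ has maximal entropy if and only if $r^u$ is cohomologous to a constant multiple of $f$. Moreover, $X$ is $C^k$-synchronisable if and only if $r^u$ is cohomologous to a $C^k$ function, and the same holds with $C^k_*$ in place of $C^k$.
\end{lemma}

\begin{proof}
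The measure $\mu^+$ is the equilibrium state of $-r^u$, which has pressure zero \cite{BR75}. Let $h$ be the topological entropy of $X/f$. By Abramov's formula $-hf$ has pressure zero, and if $\mu$ is its equilibrium state, the measure of maximal entropy of $X/f$ is the normalisation of $f\mu$. Two H\"older potentials of pressure zero have the same equilibrium state exactly when they are cohomologous, which gives the first claim.

If $r^u$ is cohomologous to $g$, then $f := T^{-1}\int_0^T g \circ \varphi_t\, dt$ is cohomologous to $g$ and has the same regularity. It is positive for large $T$, proving the second claim.
\end{proof}

In dimension three define also $r^s$ by $|d\varphi_t|_{N_s}| = \exp(-\int_0^t r^s \circ \varphi_s\, ds)$. The integrals of $r^u$ and $\bar r^u$ over a closed orbit $\gamma$ equal $\lambda^u_\gamma$, that of $r^s$ equals $\lambda^s_\gamma$, and that of $\divv X$ equals $\lambda^u_\gamma - \lambda^s_\gamma$. So $\theta_u = \theta_s = 2$ if a volume is preserved. Otherwise $\int \divv X\, d\mu^+ < 0$ by \cite{Rue96}, so some closed orbit has $\lambda^u_\gamma < \lambda^s_\gamma$ and $\theta_u < 2$. Applying this to $-X$ gives $\theta_s < 2$. Both numbers exceed $1$ by uniform hyperbolicity.

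\subsection{The angle between the weak bundles}

The projection $N_u \to N/N_s$ is an isomorphism which commutes with the flow. Let $w$ be the logarithm of the modulus of its determinant. Then $w$ is H\"older and
\begin{equation}\label{eq:w}
Xw = \bar r^u - r^u.
\end{equation}
In a flow box, use the frame $\partial_\eta + \sigma^u \partial_\xi$ of $N_u$ and the coframe $d\eta - \sigma^s d\xi$ of $N/N_s$. The projection then has matrix $1 - \sigma^s\sigma^u$. Taking into account the volumes of these two frames, we get
\begin{equation}\label{eq:w-local}
w = \log\det(1 - \sigma^s\sigma^u) + w_u + w_s, \qquad w_u \in C^\infty_u, \quad w_s \in C^\infty_s.
\end{equation}

\begin{lemma}\label{lemma:split}
Assume $r^u$ is cohomologous to $f \in C^k(\M)$, where $k \geq 1$. Then in every flow box
\[\log\det(1 - \sigma^s\sigma^u) = A + B, \qquad A \in C^k_u, \quad B \in C^k_s.\]
\end{lemma}

\begin{proof}
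Write $g := r^u - f = Xv$, so that $g \in C^k_u$. For $z'$ in the strong unstable leaf of $z$,
\[v(z') - v(z) = \int_0^\infty \big(g(\varphi_{-t}z') - g(\varphi_{-t}z)\big)\, dt.\]
All derivatives of $\varphi_{-t}$ along strong unstable leaves decay exponentially, so the integral converges in $C^k$ as a function of $z'$, uniformly in $z$. Together with $Xv = g$ this gives $v \in C^k_u$. By \eqref{eq:w} we have $X(v + w) = \bar r^u - f \in C^k_s$, and the same argument for $-X$ gives $v + w \in C^k_s$. It remains to write $w = -v + (v + w)$ and use \eqref{eq:w-local}.
\end{proof}

\section{Synchronisation in any dimension}\label{sec:sync}

In this section we prove Theorem \ref{thm:sync}. Set $\beta := \beta_u + \beta_s$. We first show that $w$ has regularity $\beta$ away from the conormal bundles of the weak foliations.

\begin{lemma}\label{lemma:product}
If $Q \in \Psi^0(\M)$ and $\WF(Q)$ is disjoint from $E_u^* \cup E_s^*$, then $Qw \in C^\beta_*(\M)$.
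\end{lemma}

\begin{proof}
The claim is microlocal. Fix a non-zero $\zeta_0 \in T_z^*\M$ outside $E_u^* \cup E_s^*$ and take a flow box centred at $z$. Choose closed conic neighbourhoods $\Gamma$ of $\zeta_0$, $\Gamma_u$ of $E_u^*(z)$ and $\Gamma_s$ of $E_s^*(z)$, with $\Gamma \cap (\Gamma_u \cup \Gamma_s) = \{0\}$. Let $\Delta_j$ be the Littlewood-Paley projectors. Set $Q_j := \Delta_j \chi_\Gamma(D)$, where $\chi_\Gamma$ is a symbol of order zero supported in $\Gamma$ and equal to $1$ at large frequencies near the direction $\zeta_0$.

Let $F \in C^\infty_u \cap C_*^{\beta_u}$ and $G \in C^\infty_s \cap C_*^{\beta_s}$ be compactly supported in the box. We claim that if the box is small, then for some $L$
\begin{equation}\label{eq:bilinear}
\|Q_j(FG)\|_{L^\infty} \leq C\, 2^{-j\beta} \big(\|F\|_{C_*^{\beta_u}} + \|F\|_{C^L_u}\big)\big(\|G\|_{C_*^{\beta_s}} + \|G\|_{C^L_s}\big).
\end{equation}
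Applying a conic Fourier multiplier, write $F = F' + F''$, where $F' \in C_*^{\beta_u}$ has spectrum in $\Gamma_u$ and, by Lemma \ref{lemma:wf}, $\|F''\|_{C_*^\beta} \leq C\|F\|_{C^L_u}$. Write $G = G' + G''$ in the same way, using $\Gamma_s$. The frequencies of $Q_j$ are at distance at least $c2^j$ from $\Gamma_u \cup \Gamma_s$. Hence there is $j_0$ such that $Q_j(F' \Delta_l H) = Q_j(G' \Delta_l H) = 0$ for any bounded $H$ and $l < j - j_0$, and the same holds with $\Delta_iF'$, $\Delta_iG'$ in place of $F'$, $G'$. Therefore
\[\|Q_j(F'G')\|_{L^\infty} \leq C \sum_{i, l \geq j - j_0} \|\Delta_i F'\|_{L^\infty} \|\Delta_l G'\|_{L^\infty} \leq C\, 2^{-j\beta} \|F'\|_{C_*^{\beta_u}} \|G'\|_{C_*^{\beta_s}}.\]
Similarly, in $Q_j(F'G'')$ and $Q_j(F''G')$ only the dyadic pieces of $G''$ and $F''$ of index at least $j - j_0$ contribute, so these terms are $O(2^{-j\beta})$. Finally $F''G'' \in C^\beta_*$, since this space is an algebra. This proves \eqref{eq:bilinear}.

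Shrink the box so that the entries of $\sigma^u$ and $\sigma^s$ are bounded by $\delta$, where $d_sd_u\delta^2 < 1$. Let $\chi$ be a cutoff supported in the box and equal to $1$ near $z$. Then
\[\chi^2 \log\det(1 - \sigma^s\sigma^u) = -\sum_{n \geq 1} \frac{\chi^2}{n} \tr\big((\sigma^s\sigma^u)^n\big).\]
The $n$-th trace contributes $(d_sd_u)^n$ products $FG$, where $F$ and $G$ are $\chi$ times monomials of degree $n$ in the entries of $\sigma^u$ and $\sigma^s$, respectively. By the Leibniz rule and the composition estimate in Zygmund spaces, each of their norms in \eqref{eq:bilinear} is at most $Cn^{L'}\delta^n$, with $C, L'$ independent of $n$. Summing over $n$, we find that $\log\det(1 - \sigma^s\sigma^u)$ is microlocally $C^\beta_*$ at $(z, \zeta_0)$. The other two terms in \eqref{eq:w-local} are microlocally smooth there by Lemma \ref{lemma:wf}, completing the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sync}]
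The closed conic sets $E_u^*$ and $E_s^*$ meet only in the zero section. So there is $P \in \Psi^0(\M)$ with $\WF(1 - P) \cap E_u^* = \emptyset$ and $\WF(P) \cap E_s^* = \emptyset$. We compute
\begin{equation}\label{eq:commutator}
r^u + X(Pw) = r^u + P(\bar r^u - r^u) + [X, P]w = (1 - P)r^u + P\bar r^u + [X, P]w,
\end{equation}
where the first equality uses \eqref{eq:w}. By Lemma \ref{lemma:wf} the functions $(1 - P)r^u$ and $P\bar r^u$ are smooth. The commutator $[X, P]$ has order zero, and its wavefront set avoids $E_u^* \cup E_s^*$. By Lemma \ref{lemma:product} the right hand side of \eqref{eq:commutator} is therefore in $C^\beta_*$. Since $Pw$ is H\"older, taking real parts shows that $r^u$ is cohomologous to a $C^\beta_*$ function, and Lemma \ref{lemma:sync} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:counter}]
A volume preserving Anosov flow is transitive. In dimension three the weak bundles are $C^1$ with derivative in the Zygmund class \cite{HK90}, so Theorem \ref{thm:sync} applies with $\beta_u = \beta_s = 2$.
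\end{proof}

\section{Roughness along stable leaves}\label{sec:rough}

From now on $\dim \M = 3$. Passing to a finite cover, we assume that $N_s$ and $N_u$ are oriented. This preserves transitivity, the numbers $\theta_{u/s}$ and the regularity of the invariant bundles.

\subsection{Parallel frames}

Set
\[\lambda_t(z) := \int_0^t \bar r^u(\varphi_sz)\, ds, \qquad \nu_t(z) := \int_0^t r^s(\varphi_sz)\, ds.\]
The strong stable leaves carry invariant affine structures, see \cite{KK07}. That is, there are smooth parametrisations $c_z \colon \R \to W^s(z)$, continuous in $z$ in the $C^\infty_{\mathrm{loc}}$ topology, with $c_z(0) = z$ and $c_z'(0)$ projecting to the positive unit vector of $N_s$, such that
\[\varphi_t(c_z(x)) = c_{\varphi_tz}(e^{-\nu_t(z)}x).\]
Two parametrisations of the same leaf differ by an affine map.

Let $n_z(x) \in N/N_s$ be obtained from the positive unit vector at $z$ by the linear holonomy of the weak stable foliation along $c_z$. By (P1) it is smooth in $x$, continuously in $z$. Since the flow preserves the foliation,
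\[d\varphi_t\, n_z(x) = e^{\lambda_t(z)}\, n_{\varphi_tz}(e^{-\nu_t(z)}x).\]

We treat two invariant objects at once, indexed by $a \in \{0, 1\}$. Each is a continuous invariant section $\e$ of a bundle of affine lines.
\begin{itemize}
\item For $a = 1$ we take the bundle of lines in $N$ transverse to $N_s$, and $\e = N_u$. Two such lines differ by an element of $\mathrm{Hom}(N/N_s, N_s)$. Let $\ell_z(x)$ be the element sending $n_z(x)$ to $c_z'(x)$.
\item For $a = 0$ we take the bundle of covectors equal to $1$ on $X$ and $0$ on $E_s$, and $\e = \alpha$, the one which also vanishes on $E_u$. Two such covectors differ by an element of $\mathrm{Hom}(N/N_s, \R)$. Let $\ell_z(x)$ be the element sending $n_z(x)$ to $1$.
\end{itemize}
In both cases $\varphi_t$ maps $\ell_z(x)$ to $e^{-\lambda_t - a\nu_t}\ell_{\varphi_tz}(e^{-\nu_t}x)$. Choose a reference section $\e_0$ of class $C^\infty_s$, let $\e_t$ be its pullback by $\varphi_t$, and define $p^t_z \in C^0(\R)$ by
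\[\e - \e_t = p^t_z\, \ell_z \quad \text{along } c_z.\]
The invariance of $\e$ gives, with $\lambda_s = \lambda_s(z)$ and $\nu_s = \nu_s(z)$,
\begin{equation}\label{eq:p-scaling}
p^{t + s}_z(x) = e^{\lambda_s + a\nu_s}\, p^{t}_{\varphi_sz}(e^{-\nu_s}x).
\end{equation}

\subsection{The dichotomy}

Call $\psi \in C_c^\infty(-1, 1)$ \emph{balanced} if $\int x^j\psi(x)\, dx = 0$ for $0 \leq j \leq 4$.

\begin{prop}\label{prop:dichotomy}
Assume that $\e$ is not uniformly smooth along strong stable leaves. Let $z$ lie in the weak unstable leaf of a closed orbit $\gamma$, and let $p$ differ from a non-zero multiple of $p^0_z$ by a smooth function near $0$. Then every sequence of positive numbers tending to zero has a subsequence $(\rho_j)$ such that, for some balanced $\psi$ and some $c > 0$,
\begin{equation}\label{eq:lower}
\Big|\int p(\rho_jx)\psi(x)\, dx\Big| \geq c\, \rho_j^{\,a + \lambda^u_\gamma/\lambda^s_\gamma}.
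\end{equation}
\end{prop}

\begin{proof}
Fix an integer $m \geq 5$ such that $(m - 1)\nu_t - \lambda_t \geq t$ on $\M$ for all large $t$. In particular $m > 1 + \lambda^u_\gamma/\lambda^s_\gamma$.

For $\tau \in [0, 1]$ the function $p^\tau_z - p^0_z$ represents $\e_0 - \e_\tau$, so it is smooth in $x$, continuously in $(\tau, z)$. By \eqref{eq:p-scaling},
\[(p_z^{t + \tau} - p_z^t)(x) = e^{\lambda_t + a\nu_t}\, (p^\tau_{\varphi_tz} - p^0_{\varphi_tz})(e^{-\nu_t}x).\]
Each derivative of order at least $m$ of this function is $O(e^{-t})$ on compact sets, uniformly in $z$. Hence the limit
\[T_z := \lim_{t \to \infty} \partial_x^m p^t_z \in \mathcal{D}'(\R)\]
exists and is continuous in $z$. Moreover $T_z - \partial_x^m p^0_z$ is a smooth function, continuous in $z$ in the $C^\infty_{\mathrm{loc}}$ topology. Passing to the limit in \eqref{eq:p-scaling} gives
\begin{equation}\label{eq:T-scaling}
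T_z(x) = e^{\lambda_s + (a - m)\nu_s}\, T_{\varphi_sz}(e^{-\nu_s}x).
\end{equation}

We claim that for every $z' \in \M$ the distribution $T_{z'}$ is non-zero on $(-1, 1)$. The set $Z := \{z' \mid T_{z'} = 0 \text{ on } \R\}$ is closed, and it is flow invariant by \eqref{eq:T-scaling}. Moving the base point along a strong stable leaf changes all the $p^t_{z'}$ by one affine substitution and one constant factor. So $Z$ is a union of weak stable leaves, and these are dense by transitivity. If $Z = \M$, then $\partial_x^mp^0_{z'}$ is uniformly smooth, hence so is $p^0_{z'}$, contrary to the assumption on $\e$. Thus $Z = \emptyset$. Now if $T_{z'}$ vanished on $(-1, 1)$, then by \eqref{eq:T-scaling} the distributions $T_{\varphi_{-t}z'}$ would vanish on intervals exhausting $\R$ as $t \to \infty$. Any limit point of the backward orbit of $z'$ would lie in $Z$, and the claim follows.

Given $\rho_j \to 0$, choose $t_j \to \infty$ such that $z_j := \varphi_{-t_j}z$ satisfies $e^{-\nu_{t_j}(z_j)} = \rho_j$. Pass to a subsequence along which $z_j \to z_*$. Take $\phi \in C_c^\infty(-1, 1)$ with $\langle T_{z_*}, \phi\rangle \neq 0$ and set $\psi := (-1)^m\partial_x^m\phi$, which is balanced. Then
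\[\int p^0_z(\rho_jx)\psi(x)\, dx = \rho_j^m \langle T_z(\rho_j\, \cdot), \phi\rangle + O(\rho_j^m) = \rho_j^a\, e^{-\lambda_{t_j}(z_j)} \langle T_{z_j}, \phi\rangle + O(\rho_j^m),\]
where we integrated by parts in the first equality and used \eqref{eq:T-scaling} in the second. The backward orbit of $z$ converges exponentially to $\gamma$, so
\[\lambda_{t_j}(z_j) = (\lambda^u_\gamma/\lambda^s_\gamma)\log(1/\rho_j) + O(1).\]
Adding a smooth function to $p^0_z$ changes the integral by $O(\rho_j^m)$. This proves \eqref{eq:lower} for large $j$.
\end{proof}

\begin{corollary}\label{cor:reg}
If $N_u$ is not smooth, then \eqref{eq:lower} holds with $a = 1$, and $\reg(N_u) = \theta_u$.
\end{corollary}

\begin{proof}
By (P1) and (P2), $N_u$ is not uniformly smooth along strong stable leaves, so Proposition \ref{prop:dichotomy} applies. If $N_u$ is $C^k$ with $k \leq 4$, then the left hand side of \eqref{eq:lower} for $p = p^0_z$ is $O(\rho_j^k)$. Hence $k \leq 1 + \lambda^u_\gamma/\lambda^s_\gamma$ for every $\gamma$, that is, $\reg(N_u) \leq \theta_u$. The reverse inequality is (P3).
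\end{proof}

Reversing time gives the corresponding statements along strong unstable leaves, for $z$ in the weak stable leaf of $\gamma$ and with exponent $a + \lambda^s_\gamma/\lambda^u_\gamma$.

\section{Entropy rigidity}\label{sec:rigid}

We now evaluate the identity of Lemma \ref{lemma:split} against a product of two balanced functions. Throughout, fix $\kappa > 0$ with $1 + 2\kappa < \min(\theta_u, \theta_s)$.

\subsection{Adapted flow boxes}

Let $z \in \M$. Choose a flow box $(t, \xi_0, \eta_0)$ centred at $z$ whose $\xi_0$-axis and $\eta_0$-axis are the affinely parametrised strong stable and strong unstable leaves of $z$. Let $J^u(\eta_0)$ be the derivative of the weak unstable holonomy along the $\eta_0$-axis, and $J^s(\xi_0)$ that of the weak stable holonomy along the $\xi_0$-axis. These are smooth positive functions equal to $1$ at $0$. Set
\[\xi := \xi_0/J^u(\eta_0), \qquad \eta := \eta_0/J^s(\xi_0).\]
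The axes keep their parametrisations, but now $d\xi$ is holonomy invariant along the $\eta$-axis and $d\eta$ is holonomy invariant along the $\xi$-axis. Call such a flow box \emph{adapted}. We work on the transversal $\{t = 0\}$ and write
\[p(\xi) := \sigma^u(\xi, 0), \qquad q(\eta) := \sigma^s(0, \eta).\]
Along the $\xi$-axis we have $\partial_\xi = c_z'$, and the class of $\partial_\eta$ in $N/N_s$ is a constant multiple of $n_z$. So $p$ differs from a non-zero multiple of $p^0_z$ (for $a = 1$) by a smooth function, as required in Proposition \ref{prop:dichotomy}. The same holds for $q$ with time reversed.

\begin{lemma}\label{lemma:adapted}
In an adapted flow box, for $|\xi|, |\eta| \leq \rho$ and any $\varepsilon > 0$,
\begin{align*}
\sigma^u(\xi, \eta) &= p(\xi) + O(\rho^{2 + \kappa}), & p(\xi) &= O(\rho^{\theta_u - \varepsilon}),\\
\sigma^s(\xi, \eta) &= q(\eta) + O(\rho^{2 + \kappa}), & q(\eta) &= O(\rho^{\theta_s - \varepsilon}).
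\end{align*}
Moreover, if $\xi = V(x, \eta)$ then $x = \xi + O(\rho^{2 + \kappa})$.
\end{lemma}

\begin{proof}
By symmetry we only treat $\sigma^u$. The function $J = \partial_xV$ satisfies $J(0, \eta) = 1$. It is $C^{2\kappa}$ in $x$ by (P3), and uniformly smooth in $\eta$ by (P1). Interpolating between $C^0$ and $C^4$ in $\eta$ gives $\|J(x, \cdot) - 1\|_{C^2} \leq C|x|^\kappa$. Since $V(0, \eta) = 0$, integration in $x$ yields
\[\|V(x, \cdot) - x\|_{C^2} \leq C|x|^{1 + \kappa}.\]
If $\xi = V(x, \eta)$ then $|x| \leq C\rho$. Using $V(x, 0) = x$ we get $\xi = x + O(\rho^{2 + \kappa})$ and
\[\sigma^u(\xi, \eta) = \partial_\eta V(x, \eta) = \partial_\eta V(x, 0) + O(\rho^{2 + \kappa}) = p(x) + O(\rho^{2 + \kappa}).\]
As $p$ is Lipschitz, we may replace $p(x)$ by $p(\xi)$. Finally $p(x) = O(|x|^{1 + \kappa})$, so $p(0) = p'(0) = 0$, and the bound on $p$ follows from (P3) and $\theta_u \leq 2$.
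\end{proof}

\subsection{Testing with balanced functions}

Given balanced $\psi_1, \psi_2$ and a continuous function $F$ on the transversal, set
\[I_\rho(F) := \iint F(\rho\xi, \rho\eta)\, \psi_1(\xi)\psi_2(\eta)\, d\xi\, d\eta.\]

\begin{lemma}\label{lemma:test}
Let $F \in C^k_u + C^k_s$, where $1 \leq k \leq 4$. Then $I_\rho(F) = O(\rho^k)$ as $\rho \to 0$. If $k = 4$, then $I_\rho(F) = o(\rho^4)$.
\end{lemma}

\begin{proof}
By symmetry we may take $F \in C^k_u$. Changing variables along the unstable curves,
\[I_\rho(F) = \frac{1}{\rho}\int_{|x| \leq C\rho} \int G_{x, \rho}(\rho\eta)\, \psi_2(\eta)\, d\eta\, dx, \qquad G_{x, \rho} := F(V(x, \cdot), \cdot)\, \psi_1\Big(\frac{V(x, \cdot)}{\rho}\Big) J(x, \cdot).\]
For $|x| \leq C\rho$, the function $V(x, \cdot)/\rho = \rho^{-1}\int_0^x J(x', \cdot)\, dx'$ is bounded in $C^\infty$ on a fixed interval, by (P1). Hence the functions $G_{x, \rho}$ are bounded in $C^k$, and for $k = 4$ their fourth derivatives are equicontinuous. Expand $G_{x, \rho}$ at $0$ by Taylor's formula. The polynomial part is annihilated by $\psi_2$, and the remainder gives the stated bounds.
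\end{proof}

\begin{prop}\label{prop:obstruction}
Assume that neither weak bundle is smooth. If $k = 4$ or $k > \theta_u + \theta_s$, then $r^u$ is not cohomologous to a $C^k$ function.
\end{prop}

\begin{proof}
Suppose it is. We may assume $k \leq 4$. Choose closed orbits $\gamma_1, \gamma_2$ such that
\[k_0 := \Big(1 + \frac{\lambda^u_{\gamma_1}}{\lambda^s_{\gamma_1}}\Big) + \Big(1 + \frac{\lambda^s_{\gamma_2}}{\lambda^u_{\gamma_2}}\Big) < \theta_u + \theta_s + \frac{\kappa}{2}.\]
In the dissipative case $\theta_u + \theta_s < 4$, so we can also arrange that $k_0 < k$. In the volume preserving case $k_0 = k = 4$. By transitivity there is a point $z$ in the weak unstable leaf of $\gamma_1$ and in the weak stable leaf of $\gamma_2$. Take an adapted flow box centred at $z$.

Apply Corollary \ref{cor:reg} to $X$, and then to $-X$ along the resulting subsequence. We obtain balanced $\psi_1, \psi_2$ and $\rho_j \to 0$ such that
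\begin{equation}\label{eq:product-lower}
\big|I_{\rho_j}\big(p(\xi)q(\eta)\big)\big| = \Big|\int p(\rho_j\xi)\psi_1(\xi)\, d\xi\Big| \cdot \Big|\int q(\rho_j\eta)\psi_2(\eta)\, d\eta\Big| \geq c\, \rho_j^{k_0}.
\end{equation}
Next, use Lemma \ref{lemma:adapted} with $\varepsilon = \kappa/2$. Since $1 < \theta_u, \theta_s \leq 2$, for $|\xi|, |\eta| \leq \rho$ we have
\[\log(1 - \sigma^s\sigma^u) = -p(\xi)q(\eta) + O(\rho^{\theta_u + \theta_s + \kappa/2}) = -p(\xi)q(\eta) + o(\rho^{k_0}).\]
On the other hand, Lemmas \ref{lemma:split} and \ref{lemma:test} give $I_\rho\big(\log(1 - \sigma^s\sigma^u)\big) = o(\rho^{k_0})$ in both cases. This contradicts \eqref{eq:product-lower}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:sharp}]
If $N_u$ is smooth then so is $r^u$. If $N_s$ is smooth then so is $\bar r^u$, which is cohomologous to $r^u$ by \eqref{eq:w}. In either case $X$ is $C^\infty$-synchronisable by Lemma \ref{lemma:sync}, and both sides of \eqref{eq:sum} are infinite.

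Assume now that neither bundle is smooth. By (P3) and Theorem \ref{thm:sync}, $X$ is $C^k$-synchronisable for $k < \theta_u + \theta_s$. By Proposition \ref{prop:obstruction} and Lemma \ref{lemma:sync}, it is not $C^k$-synchronisable for $k \geq 4$, nor for $k > \theta_u + \theta_s$. This proves Theorem \ref{thm:main} and the table. Formula \eqref{eq:sum} follows from Corollary \ref{cor:reg} applied to $\pm X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
For Item 1, Theorem \ref{thm:main} gives a smooth weak bundle, and the orbit equivalence is then \cite[Theorem 4.7]{Ghy93}. Existence in Item 2 is also part of Theorem \ref{thm:main}. For uniqueness, suppose that $X/f_1$ and $X/f_2$ both have the required property. By Lemma \ref{lemma:sync}, after rescaling we have $f_1 - f_2 = Xv$, and $v$ is smooth by \cite{LMM86}. Flowing each point $z$ along $X/f_2$ for time $v(z)$ is then a smooth conjugacy from $X/f_1$ to $X/f_2$.
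\end{proof}

\section{Flows with a Lipschitz strong bundle}\label{sec:strong}

In this final section we run the same argument with the invariant form $\alpha$, defined by $\alpha(X) = 1$ and $\ker\alpha = E_s \oplus E_u$, in place of $N_u$.

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Along a strong unstable leaf $E_u$ is smooth and $E_s$ is Lipschitz, so $\alpha$ is Lipschitz there. Consider Proposition \ref{prop:dichotomy} for $-X$, with $a = 0$. The integral in \eqref{eq:lower} is $O(\rho_j)$, while $\lambda^s_\gamma/\lambda^u_\gamma < 1$ for some $\gamma$ because $X$ is dissipative. Hence $\alpha$ is uniformly smooth along strong unstable leaves. Being flow invariant, it is of class $C^\infty_u$.

Suppose first that $\alpha$ is also uniformly smooth along strong stable leaves. Then it is smooth by (P2). The invariant density $|\alpha \wedge d\alpha|$ vanishes since $X$ is dissipative, and as $\iota_Xd\alpha = 0$ we get $d\alpha = 0$. A closed form with $\alpha(X) = 1$ yields a global section, so $\M$ is the mapping torus of an Anosov diffeomorphism of $\mathbb{T}^2$ and $b_1(\M) = 1$. The periods of $\alpha$ therefore form a discrete group, and the flow is a constant time suspension.

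In the remaining case Proposition \ref{prop:dichotomy} applies to $\alpha$ along strong stable leaves. We claim that $N_s$ is smooth. This will finish the proof, since $E_s = \ker\alpha \cap (\R X \oplus E_s)$ is then $C^\infty_u$ as well as $C^\infty_s$, hence smooth by (P2).

Assume $N_s$ is not smooth, and consider an adapted flow box centred at a point $z$. Write $\alpha = dt + \alpha_1\, d\xi + \alpha_2\, d\eta$, and let $\partial_\xi + \sigma^s\partial_\eta + \tau\partial_t$ span $E_s$. Then $\alpha_1, \alpha_2 \in C^\infty_u$ and $\tau \in C^\infty_s$. Since $\alpha$ vanishes on $E_s$,
\begin{equation}\label{eq:strong}
\alpha_2\sigma^s = -\alpha_1 - \tau \in C^\infty_u + C^\infty_s.
\end{equation}
Set $\tilde p(\xi) := \alpha_2(\xi, 0)$. On the $\xi$-axis $\alpha = dt + \tilde p\, d\eta$, so $\tilde p$ differs from a non-zero multiple of $p^0_z$ (for $a = 0$) by a smooth function. Also $\tilde p(0) = 0$, and $\tilde p$ is $C^{\theta_u - 1 - \varepsilon}$ for every small $\varepsilon > 0$, by (P3). For $|\xi|, |\eta| \leq \rho$ and $\xi = V(x, \eta)$ we obtain
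\[\alpha_2(\xi, \eta) = \tilde p(x) + O(\rho) = \tilde p(\xi) + O\big(\rho + \rho^{2(\theta_u - 1 - \varepsilon)}\big),\]
where we used $\alpha_2 \in C^\infty_u$ in the first equality and Lemma \ref{lemma:adapted} in the second. Since $0 < \theta_u - 1 < 1$, another application of Lemma \ref{lemma:adapted} gives $\kappa' > 0$, independent of $z$, such that
\[\alpha_2\sigma^s = \tilde p(\xi)q(\eta) + O(\rho^{\theta_u + \theta_s - 1 + \kappa'}).\]
Choose closed orbits $\gamma_1, \gamma_2$ with
\[k_1 := \frac{\lambda^u_{\gamma_1}}{\lambda^s_{\gamma_1}} + 1 + \frac{\lambda^s_{\gamma_2}}{\lambda^u_{\gamma_2}} < \min(4,\, \theta_u + \theta_s - 1 + \kappa'),\]
and take $z$ in the weak unstable leaf of $\gamma_1$ and the weak stable leaf of $\gamma_2$. Apply Proposition \ref{prop:dichotomy} to $\tilde p$, and Corollary \ref{cor:reg} for $-X$ to $q$. We get balanced $\psi_1, \psi_2$ and $\rho_j \to 0$ with $|I_{\rho_j}(\alpha_2\sigma^s)| \geq c\rho_j^{k_1}$ for large $j$. By \eqref{eq:strong} and Lemma \ref{lemma:test} this quantity is $o(\rho_j^4)$, a contradiction.
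\end{proof}

\end{document}
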